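\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\sech}{\operatorname{sech}}
\title{Area-minimizing hypersurfaces with free fundamental group and stable hypersurfaces of exponential growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For large $n$ we construct area-minimizing hypercones in $\R^{n+1}$ whose links are products of a sphere with a surface of high genus, and smooth complete area-minimizing hypersurfaces whose fundamental groups are free of high rank. As an application, we obtain complete stable minimal hypersurfaces immersed in $\R^{n+1}$ which have exponential volume growth and carry nonconstant bounded harmonic functions.
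\end{abstract}

\section{Introduction}

This paper concerns the topology and the function theory of complete stable minimal hypersurfaces in $\R^{n+1}$ when $n$ is large. We begin with some background.

A two-sided minimal immersion $M^n\to\R^{n+1}$ with second fundamental form $A$ is \emph{$\delta$-stable} if it satisfies the weighted Poincar\'e inequality
\[
\int_M|\nabla f|^2\ge\delta\int_M|A|^2f^2\qquad\text{for all } f\in C_c^\infty(M),
\]
and \emph{stable} if this holds with $\delta=1$. An oriented hypersurface is \emph{area-minimizing} if each compact piece of it has least mass among integral currents with the same boundary. Such hypersurfaces are stable.

For $n\le 6$ a complete stable minimal hypersurface is a hyperplane. This is due to do Carmo--Peng, Fischer-Colbrie--Schoen and Pogorelov \cite{dCP,FS,Po} for $n=2$, to Chodosh--Li \cite{CL} for $n=3$, to Chodosh--Li--Minter--Stryker \cite{CLMS} for $n=4$, to Mazet \cite{Ma} for $n=5$, and to Hong--Li--Wang \cite{HLW} for $n=6$. For $n\ge7$ there are nonflat examples \cite{BDG,HS}, and the problem becomes to find what stability says about the manifold $M$.

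The known restrictions come from harmonic objects of finite energy. On a complete stable $M$, harmonic functions with finite Dirichlet integral are constant (Schoen--Yau \cite{SY}), $L^2$ harmonic $1$-forms vanish (Palmer \cite{Pa}), and there is only one end (Cao--Shen--Zhu \cite{CSZ}). Li and Wang treated finite index \cite{LW1} and general weighted Poincar\'e inequalities \cite{LW2}. Building on their work, Cheng and Zhou \cite{CZ} showed that for $n\ge3$ a complete $\frac{n-2}{n}$-stable hypersurface with bounded $|A|$ has one end or is a catenoid; see \cite{CMMR} for later developments. If $M$ is area-minimizing, then it also has Euclidean volume growth, and its positive harmonic functions are constant (Bombieri--Giusti \cite{BG}).

The classical examples suggest that much more could be true. The minimizing hypercones with an isolated singularity found in \cite{BDG,Lw,FK,La} are cones over isoparametric hypersurfaces, whose fundamental groups are virtually abelian. The further stable cones of Hsiang and Sterling \cite{HSt} are cones over topological spheres. It is therefore natural to ask whether a complete stable minimal hypersurface must have a small fundamental group, whether its volume grows at most polynomially, and whether boundedness can replace finite energy in the theorem of Schoen and Yau. We show that all three answers are negative.

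Let $\Sigma_g$ be the closed orientable surface of genus $g$, and let $H_g$ be the interior of the three-dimensional handlebody of genus $g$.

\begin{thm}\label{main}
For every sufficiently large odd integer $g$ there is $n_0(g)$ such that, for all $n\ge n_0(g)$, the space $\R^{n+1}$ contains
\begin{enumerate}
\item[1)] an area-minimizing hypercone with an isolated singularity, whose link is diffeomorphic to $\Sigma_g\times\Sp^{n-3}$;
\item[2)] a smooth, complete, properly embedded area-minimizing hypersurface diffeomorphic to $H_g\times \Sp^{n-3}$. Its fundamental group is free of rank $g$.
\end{enumerate}
\end{thm}

In particular, these cones are not isoparametric. We know of no earlier area-minimizing hypercone with an isolated singularity whose link has nonamenable fundamental group, and of no earlier complete stable minimal hypersurface in Euclidean space with such a group. Passing to covering spaces gives two consequences.

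\begin{cor}\label{growth}
For every sufficiently large $n$ there is a complete, simply connected, stable minimal hypersurface immersed in $\R^{n+1}$, with bounded $|A|$, such that
\begin{enumerate}
\item[1)] its geodesic balls about a fixed point satisfy $\operatorname{Vol}B(R)\ge c\,e^{cR}$ for some $c>0$ and all $R\ge1$;
\item[2)] it carries a nonconstant bounded harmonic function.
\end{enumerate}
\end{cor}

\begin{cor}\label{groups}
Let $n$ be sufficiently large. Every countable free group is the fundamental group of a complete stable minimal hypersurface immersed in $\R^{n+1}$. Every countable group acts freely, properly and isometrically on such a hypersurface.
\end{cor}

Thus a stable hypersurface can have infinite first Betti number, although it has one end and no $L^2$ harmonic $1$-form.

The construction compares two scales. By Lawlor's method \cite{La}, the cone over a minimal hypersurface of $\Sp^n$ is minimizing once the hypersurface is nearly flat at scale $1/n$. On the other hand, $O(n-2)$-invariant minimal hypersurfaces of $\Sp^n$ correspond to minimal surfaces in a three-dimensional metric. At scale $1/\sqrt n$ this metric converges to the Gaussian metric, whose minimal surfaces are the self-shrinkers of mean curvature flow. So any topology that we can produce at this larger scale, uniformly in $n$, occurs in a minimizing cone. The appearance of parabolic problems as limits of elliptic ones is a familiar idea; see Ilmanen \cite{Il} and Davey \cite{Da}.

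We produce the topology by doubling a sphere. The uniformity in the metric is the essential point of the next statement.

\begin{thm}\label{double}
Given $K>1$ there is $N_0$ with the following property. Let $h:[-1/K,1/K]\to[1/K,K]$ be smooth, with
\begin{equation}\label{h}
h(0)=1,\qquad h'(0)=0,\qquad h''(0)=-2,\qquad \|h\|_{C^6}\le K.
\end{equation}
Then for each $N\ge N_0$ the manifold $\Sp^2\times(-1/K,1/K)$, with the metric $dz^2+h(z)^2g_{\Sp^2}$, contains a closed embedded minimal surface which bounds a handlebody of genus $2N-1$. For fixed $K$ and $N$, these surfaces lie in a compact set of embedded $C^2$ surfaces that does not depend on $h$.
\end{thm}

The method of proof is the linearized doubling of Kapouleas \cite{Ka}, with the linear analysis on the catenoid taken from Mazzeo and Pacard \cite{MP}. Kapouleas and McGrath \cite{KM} doubled minimal spheres in fixed symmetric metrics, including the spherical self-shrinker. We must fix the genus first and vary the metric afterwards, so we give a complete proof in Section 2. Theorem \ref{main} and its corollaries are proved in Section 3.

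All manifolds below are connected, and stable hypersurfaces are two-sided.

\section{Doubling of a minimal sphere}

In this section we prove Theorem \ref{double}. By \eqref{h}, the sphere $\Sp^2\times\{0\}$ is totally geodesic and has Jacobi operator
\[
L=\Delta_{\Sp^2}+4.
\]
This operator is invertible, because $4$ is not of the form $j(j+1)$.

The positive constants $c,C$ depend only on $K$, and $N$ is always large. We write $X\lesssim Y$ if $|X|\le CN^CY$. The necks will have size $\tau$ with $e^{-CN}\le\tau\le e^{-cN}$. Hence $\log\tau\lesssim1$, and any positive power of $\tau$ absorbs the factor hidden in $\lesssim$. We fix a smooth function $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\medskip
\noindent{\bf The positions of the necks.}
Let $G\subset O(3)$ be generated by the rotation through $2\pi/N$ about the polar axis, the reflection in the zero meridian, and the reflection in the equator. It acts trivially on $z$, and all our surfaces and functions will be $G$-invariant.

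For $\sigma$ in a fixed compact subinterval of $(0,\pi/2)$, let $p$ be the point of longitude $0$ and latitude $\sigma$. Its orbit $P$ has $2N$ points. Put $\rho=\operatorname{dist}(\cdot,P)$, and choose $d=c/N$ so that the discs of radius $4d$ about the points of $P$ are disjoint. Let $w=(w_1,w_2)$ be normal coordinates at $p$, with $w_1$ pointing north. Invariant functions are even in $w_2$.

Let $\Gamma(x,q)$ solve $L\Gamma(\cdot,q)=2\pi\delta_q$. It depends only on $r=\operatorname{dist}(x,q)$, and $\Gamma=\log r+\gamma_0+O(r^2|\log r|)$ as $r\to0$. Set $\Phi=\sum_{q\in P}\Gamma(\cdot,q)$. For $|w|\le2d$,
\begin{equation}\label{Phi}
\Phi-(\log\rho+a+bw_1)\lesssim\rho^2|\log\rho|,
\end{equation}
where
\[
a(\sigma)=\gamma_0+\sum_{q\in P\setminus\{p\}}\Gamma(p,q),\qquad
b(\sigma)=\sum_{q\in P\setminus\{p\}}\partial_{w_1}\Gamma(\cdot,q)\big|_p .
\]
Here and in the expansions below, each derivative costs a factor $\rho^{-1}$. Clearly $|b|\le CN\log N$. Differentiating the sum of $\Gamma(q,q')$ over all pairs of distinct points of $P$, and using the symmetry of $\Gamma$, we find
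\begin{equation}\label{ab}
a'(\sigma)=2b(\sigma).
\end{equation}

\begin{lem}\label{position}
There is a compact interval $I\subset(0,\pi/2)$ such that, for large $N$:
\begin{enumerate}
\item[1)] if $\sigma\in I$, then $cN\le a\le CN$, and $\Phi\ge cN$ on $\{\rho\ge e^{-2a/3}\}$;
\item[2)] there are $\sigma_-<\sigma_+$ in $I$ with $b(\sigma_-)\ge1$ and $b(\sigma_+)\le-1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\varphi_\sigma(x)$ be the sum of the averages of $\Gamma(x,\cdot)$ over the two parallels of latitude $\pm\sigma$. The term of $\Phi(x)$ coming from the nearest point of $P$ is $\log\rho(x)+O(1)$. The other terms form Riemann sums for a logarithmic singularity, and those with $\operatorname{dist}(x,q)<\epsilon$ contribute $O(\epsilon|\log\epsilon|N+\log N)$. Thus, uniformly in $x$ and $\sigma$,
\begin{equation}\label{riemann}
\Phi=\log\rho+N\varphi_\sigma+o(N),\qquad a=N\varphi_\sigma(p)+o(N).
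\end{equation}

For functions of the latitude $\ell$, the equation $Ly=0$ reads $(\cos\ell\,y')'+4\cos\ell\,y=0$. Let $y_1$ be the solution that is regular and equal to $1$ at the north pole. Let $y_2$ be the even solution with $y_2(0)=1$.

Put $\ell_0=\arcsin(1/\sqrt3)$. The cap $\{\ell>\ell_0\}$ and the band $\{|\ell|<\ell_0\}$ are nodal domains of $3\sin^2\ell-1$, so both have first Dirichlet eigenvalue $6>4$. Hence $y_1>0$ on $[\ell_0,\pi/2]$ and $y_2>0$ on $[0,\ell_0]$. The open hemisphere and the twice punctured sphere have first eigenvalues $2$ and $0$, both less than $4$. Hence $y_1$ and $y_2$ both vanish somewhere in $(0,\pi/2)$.

Let $\ell_1$ be the largest zero of $y_1$ and $\ell_2$ the smallest positive zero of $y_2$, so that $0<\ell_1<\ell_0<\ell_2<\pi/2$. The Wronskian $D=\cos\ell\,(y_1'y_2-y_1y_2')$ is constant, and evaluation at $\ell_1$ shows that $D>0$.

The function $\varphi_\sigma$ is even and continuous, solves $L\varphi_\sigma=0$ off the two parallels, and has a jump of $1/\cos\sigma$ in its derivative at $\ell=\sigma$. Therefore
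\[
\varphi_\sigma(\ell)=D^{-1}\,y_1(\max\{\ell,\sigma\})\,y_2(\min\{\ell,\sigma\}),\qquad \ell\ge0.
\]
For $\sigma\in(\ell_1,\ell_2)$ this is a positive Lipschitz function on $\Sp^2$. The value $\lambda(\sigma)=\varphi_\sigma(p)=y_1(\sigma)y_2(\sigma)/D$ tends to zero at $\ell_1$ and $\ell_2$. Choose a compact interval $I\subset(\ell_1,\ell_2)$ on which $\lambda$ takes an interior value greater than both endpoint values. Then 2) follows from \eqref{ab}, \eqref{riemann} and the mean value theorem.

The bounds on $a$ follow from \eqref{riemann}. That formula also gives $\Phi\ge N\min\varphi_\sigma+o(N)$ where $\rho\ge1/N$, and $\Phi\ge a/3+o(N)$ where $e^{-2a/3}\le\rho\le1/N$. This proves 1).
\end{proof}

\noindent{\bf The initial surfaces.}
Fix solutions $J_0,J_1$ of $LJ=0$ near $p$ that are even in $w_2$ and have first order Taylor polynomials $1$ and $w_1$. For $\omega=(\omega^0,\omega^1)\in\R^2$, let $V[\omega]$ be the invariant function supported in $\{\rho\le2d\}$ which equals $\chi(\rho/d)(\omega^0J_0+\omega^1J_1)$ near $p$. Then $LV[\omega]$ is supported in $\{d\le\rho\le2d\}$.

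For parameters $\zeta=(\sigma,t_0,t_1,t_2)\in[\sigma_-,\sigma_+]\times[-1,1]^3$, put
\[
\tau=2e^{t_0-a(\sigma)},\qquad r_1=\tau^{3/5},\qquad \mu_\pm=(-t_0\pm t_1,\,-b\pm t_2)\in\R^2.
\]
In the coordinates $(w,z)$ take the Euclidean catenoid
\[
(\tau\cosh s\cos\theta,\ \tau\cosh s\sin\theta,\ \tau s).
\]
Rotate it about the $w_2$-axis so that the plane $z=0$ goes to $z=w_1\tan(\tau t_2)$, and then translate it vertically by $\tau t_1$. Call the result $\mathcal C$. Over $\tau^{9/10}\le\rho\le2r_1$ it consists of two graphs $z=\pm k_\pm$, with
\[
k_\pm-\tau(\log\rho+a-t_0)\mp\tau(t_1+t_2w_1)\lesssim\tau^3\rho^{-2}.
\]
Define $F_\pm=\tau\Phi+\tau V[\mu_\pm]$. By \eqref{Phi} and the choice of $\mu_\pm$,
\begin{equation}\label{match}
k_\pm-F_\pm\lesssim\tau^3r_1^{-2}+\tau r_1^2\qquad\text{for } r_1\le\rho\le2r_1.
\end{equation}
Let $M_\zeta$ be the invariant surface which consists of $\mathcal C$ and its $G$-images over $\{\rho\le r_1\}$, and of the two sheets
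\[
z=\pm\big[\chi(\rho/r_1)\,k_\pm+(1-\chi(\rho/r_1))\,F_\pm\big]
\]
over $\{\rho\ge r_1\}$. It does not depend on $h$.

Since $|V[\mu_\pm]|\le C\log N$, Lemma \ref{position} gives $F_\pm\ge cN\tau$ on $\{\rho\ge r_1\}$. So $M_\zeta$ is embedded, with normal injectivity radius at least $c\tau$. It bounds the product of an interval with a sphere having $2N$ holes, which is a handlebody of genus $2N-1$.

We regard $\rho$ as a function on $M_\zeta$ by projection. On each neck it is comparable to $\tau\cosh s$. Near any point $x$, the surface has bounded geometry after the ambient metric is multiplied by $\rho(x)^{-2}$. Let $B_x\subset M_\zeta$ be the ball of radius $1/10$ about $x$ in this rescaled metric, and use the same metric to define
\[
\|u\|_{k,\beta}=\sup_x\rho(x)^{-\beta}\|u\|_{C^{k,1/2}(B_x)}.
\]
Throughout, $\gamma=11/10$. For $\omega=(\omega_+,\omega_-)\in\R^2\times\R^2$, let $W[\omega]$ be the function on $M_\zeta$ equal to $LV[\omega_\pm]$ on the sheet $\pm$ and to zero on the necks.

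Orient $M_\zeta$ by the normal $\nu$ pointing out of the handlebody. Let $H(u)$ be the mean curvature of the normal graph of $u$, with the sign chosen so that its linearization at $0$ is $\mathcal L=\Delta+|A|^2+\operatorname{Ric}(\nu,\nu)$.

\begin{lem}\label{error}
$H(0)=\tau W[\mu]+E$, where $\|E\|_{0,\gamma-2}\lesssim\tau^{57/50}$.
\end{lem}

\begin{proof}
In the coordinates $X=(w,z)$ the ambient metric differs from the Euclidean one by $O(|X|^2)$. On the necks $\{\rho\le r_1\}$ we have $|X|\lesssim\rho$ and $|A|\lesssim\rho^{-1}$, so $H(0)\lesssim\rho$ there.

A graph $z=F$ has area $\int h(F)\sqrt{h(F)^2+|\nabla F|^2}$. By \eqref{h}, its mean curvature is
\[
LF+O\big((F^2+|\nabla F|^2)|\nabla^2F|+F^2+|F||\nabla F|^2\big),
\]
and the same holds for $z=-F$ with the downward normal. On our sheets $\nabla^jF\lesssim\tau\rho^{-j}$, so the remainder is $\lesssim\tau^3\rho^{-4}+\tau^2$. The linear term is $\tau LV[\mu_\pm]$, apart from the error in $\{r_1\le\rho\le2r_1\}$ that is controlled by \eqref{match}. The same bounds hold for the rescaled derivatives. Hence
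\[
\|E\|_{0,\gamma-2}\lesssim r_1^{3-\gamma}+\tau^3r_1^{-2-\gamma}+\tau r_1^{2-\gamma}+\tau^2\lesssim\tau^{57/50}.\qedhere
\]
\end{proof}

\noindent{\bf The linear equation.}

\begin{lem}\label{linear}
There is a linear map $f\mapsto(u,\omega)$, defined on invariant functions on $M_\zeta$, such that
\[
\mathcal Lu=f+W[\omega],\qquad \|u\|_{2,\gamma}+|\omega|\lesssim\|f\|_{0,\gamma-2}.
\]
\end{lem}

\begin{proof}
Assume $\|f\|_{0,\gamma-2}=1$. We solve first on the catenoid and then on the sphere.

The Euclidean Jacobi operator of the complete catenoid $\mathcal C$ is
\[
\mathcal L_0=(\tau\cosh s)^{-2}\big(\partial_s^2+\partial_\theta^2+2\sech^2s\big).
\]
Consider the equation $(\partial_s^2+\partial_\theta^2+2\sech^2s)v=\psi$ with $|\psi|\le\cosh^\gamma s$, and expand in the modes $e^{ij\theta}$. We have
\[
(\partial_s^2-j^2+2\sech^2s)\cosh^\gamma s\le-(j^2-\gamma^2-2)\cosh^\gamma s,
\]
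and $\gamma^2+2<4$. For $|j|\ge2$ the maximum principle therefore gives a solution with $|v_j|\le(j^2-\gamma^2-2)^{-1}\cosh^\gamma s$. It is the only solution that is $O(\cosh^\gamma s)$, as one sees by using a slightly larger exponent.

For $|j|\le1$ take the solution with zero Cauchy data at $s=0$. The homogeneous solutions are $\tanh s$ and $s\tanh s-1$ for $j=0$, and $\sech s$ and $\sinh s+s\sech s$ for $|j|=1$. So the kernel in the variation of constants formula is at most $Ce^{|s-s'|}$ for $s'$ between $0$ and $s$. Since $\gamma>1$, we get $|v_j|\le C\cosh^\gamma s$. Summing over $j$ gives $|v|\le C\cosh^\gamma s$.

Together with Schauder estimates, this yields on each neck a solution of $\mathcal L_0u_1=\chi(4\rho/r_1)f$ whose weighted norm is $\lesssim1$. Put
\[
u_2=\chi(2\rho/r_1)\,u_1,\qquad f_2=f-\mathcal L_0u_2.
\]
Then $u_2$ is supported in the necks, $f_2$ vanishes on $\{\rho\le r_1/4\}$, and $\|f_2\|_{0,\gamma-2}\lesssim1$.

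By projection, $f_2$ defines two functions $f_\pm$ on $\Sp^2$ which vanish near $P$. Solve $Lv_\pm=f_\pm$ on $\Sp^2$. Since $|f_\pm|\lesssim\sum_{q\in P}\operatorname{dist}(\cdot,q)^{\gamma-2}$, the representation by $\Gamma$ gives $\|v_\pm\|_{C^{1,\gamma-1}}\lesssim1$. Choose $\omega_\pm$ so that $\tilde v_\pm=v_\pm+V[\omega_\pm]$ vanishes together with its gradient on $P$. This is possible by invariance. Then
\[
|\omega|\lesssim1,\qquad L\tilde v_\pm=f_\pm+LV[\omega_\pm],\qquad \tilde v_\pm\lesssim\rho^\gamma.
\]
On $\{\rho<r_1/4\}$ we have $L\tilde v_\pm=0$, so interior estimates improve the last bound to $\tilde v_\pm\lesssim r_1^{\gamma-2}\rho^2$ on $\{\rho\le r_1/8\}$. Schauder estimates give the corresponding bounds on derivatives.

Put $r_0=\tau^{4/5}$ and
\[
u=u_2+(1-\chi(\rho/r_0))\,\tilde v_\pm,
\]
using $\tilde v_\pm$ on the sheet $\pm$. Then $\|u\|_{2,\gamma}\lesssim1$ and $\mathcal Lu=f+W[\omega]+Rf$, where the remainder $Rf$ has three sources.
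\begin{itemize}
\item On $\{\rho\le r_1\}$ the rescaled ambient metric is Euclidean up to terms $\lesssim r_1^2$. Replacing $\mathcal L_0$ by $\mathcal L$ costs $\lesssim r_1^2$.
\item On $\{\rho\ge r_0\}$ the surface consists of two graphs whose rescaled heights, with their derivatives, are $\lesssim\tau/r_0$. Replacing $L$ by $\mathcal L$ costs $\lesssim\tau/r_0$.
\item The cutoff at $r_0$ costs $\lesssim(r_0/r_1)^{2-\gamma}$.
\end{itemize}
Thus $\|Rf\|_{0,\gamma-2}\lesssim\tau^{1/6}$, and $\|R\|\le1/2$ for large $N$. Apply the construction to $(1+R)^{-1}f$ in place of $f$.
\end{proof}

Now we can finish the construction.

\begin{proof}[Proof of Theorem \ref{double}]
Write $H(u)=H(0)+\mathcal Lu+Q(u)$. In the rescaled metric on $B_x$, the displacement $u$ has size at most $\rho^{\gamma-1}\|u\|_{2,\gamma}\le C\|u\|_{2,\gamma}$. Hence
\[
\|Q(u)-Q(u')\|_{0,\gamma-2}\lesssim(\|u\|_{2,\gamma}+\|u'\|_{2,\gamma})\,\|u-u'\|_{2,\gamma}
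\]
whenever both norms are at most $\tau$. By Lemmas \ref{error} and \ref{linear}, and since $57/50>9/8$, the map $f\mapsto-E-Q(u(f))$ is a contraction of the ball $\|f\|_{0,\gamma-2}\le\tau^{9/8}$. Its fixed point gives $u$ and $\omega$ with
\begin{equation}\label{solution}
H(u)=W[\tau\mu+\omega],\qquad\|u\|_{2,\gamma}+|\omega|\lesssim\tau^{9/8}.
\end{equation}

The vector $\omega$ depends continuously on $\zeta$. Indeed, if $\zeta_i\to\zeta$, then $M_{\zeta_i}\to M_\zeta$ smoothly, and the fixed points subconverge in weaker H\"older norms. Each step of Lemma \ref{linear} passes to such limits, because each linear problem there has a unique solution and the Neumann series converges uniformly. So the limit is the unique fixed point for $\zeta$.

By the definition of $\mu_\pm$, taking half sums and half differences turns the equation $\tau\mu+\omega=0$ into
\[
(b(\sigma),t_0,t_1,t_2)=e(\zeta),
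\]
where $e$ is continuous and $|e|\lesssim\tau^{1/8}$. For large $N$ we have $|e|<1$. By Lemma \ref{position}, each component of $(b,t_0,t_1,t_2)-e$ has opposite signs on the corresponding pair of opposite faces of the parameter box. The Poincar\'e--Miranda theorem gives a solution $\zeta$.

For this $\zeta$ the graph of $u$ is minimal, hence smooth. By \eqref{solution}, $|u|$ is much smaller than the normal injectivity radius of $M_\zeta$. So the graph is embedded and isotopic to $M_\zeta$. Finally, for fixed $N$ the surfaces $M_\zeta$ form a compact family independent of $h$, and the bounds \eqref{solution} are uniform in $h$. The Arzel\`a--Ascoli theorem gives the last assertion.
\end{proof}

\section{Application to minimal hypersurfaces}

We first describe the metrics to which Theorem \ref{double} will be applied.

\medskip
\noindent{\bf Example 3.1.} Let $O(m+1)$ act on $\Sp^{m+3}\subset\R^3\times\R^{m+1}$ through the second factor. Write a point as $(x,y)$ with $|x|=\sin\vartheta$ and $|y|=\cos\vartheta$. The orbit space is a hemisphere of $\Sp^3$, with the metric $\bar g=d\vartheta^2+\sin^2\vartheta\,g_{\Sp^2}$.

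A closed embedded surface $S$ in the open hemisphere has as preimage a closed embedded hypersurface $\Lambda\cong S\times\Sp^m$, of volume $|\Sp^m|\int_S\cos^m\vartheta$. The mean curvature of $\Lambda$ is invariant, so $\Lambda$ is minimal exactly when $S$ is minimal for the metric $\cos^m\vartheta\,\bar g$. This is the reduction of Hsiang and Lawson \cite{HL}.

The function $\eta=\sin\vartheta\cos^{m/2}\vartheta$ has its maximum at the angle $\vartheta_0$ with $\tan^2\vartheta_0=2/m$. Put
\[
z=\frac1{\eta(\vartheta_0)}\int_{\vartheta_0}^{\vartheta}\cos^{m/2}t\,dt,\qquad h_m(z)=\frac{\eta(\vartheta)}{\eta(\vartheta_0)}.
\]
Then
\[
\eta(\vartheta_0)^{-2}\cos^m\vartheta\;\bar g=dz^2+h_m(z)^2g_{\Sp^2}.
\]
We have $h_m(0)=1$ and $h_m'(0)=0$. Since $d\vartheta/dz=\sin\vartheta_0$ at $z=0$,
\[
h_m''(0)=\sin^2\vartheta_0\,(\log\eta)''(\vartheta_0)=-1-\frac m2\tan^2\vartheta_0=-2.
\]

In the variable $t=\sqrt m\,\vartheta$, the functions $\sqrt m\sin\vartheta$ and $\cos^m\vartheta$ converge smoothly on compact intervals to $t$ and $e^{-t^2/2}$, and $\sqrt m\,\vartheta_0\to\sqrt2$. So there is one constant $K$ such that $h_m$ satisfies the hypotheses of Theorem \ref{double} for all large $m$. Moreover, on $\Sp^2\times[-1/K,1/K]$ the metrics $m\bar g$ converge smoothly to a flat metric, and $\vartheta\le C/\sqrt m$ there.

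\medskip
The next lemma is a crude case of Lawlor's curvature criterion \cite{La}. We include its short proof.

\begin{lem}\label{lawlor}
Let $n\ge100$, and let $\Lambda^{n-1}\subset\Sp^n$ be a closed embedded minimal hypersurface. Suppose that $|A_\Lambda|\le n/10$ and that the normal injectivity radius of $\Lambda$ is greater than $4/n$. Then the cone over $\Lambda$ is area-minimizing in $\R^{n+1}$.
\end{lem}

\begin{proof}
Let $r$ be the distance to the origin. Let $\theta$ be the signed distance to $\Lambda$ in $\Sp^n$ and $\pi$ the nearest point projection onto $\Lambda$, both extended to be constant on rays. Put $f(\theta)=(1-n^2\theta^2/16)_+$. The $(n-1)$-form
\[
\psi=\frac{r^n}{n}\,f(\theta)\,\pi^*\mathrm{vol}_\Lambda,
\]
extended by zero outside $\{|\theta|\le4/n\}$, is Lipschitz on $\R^{n+1}$. Away from the origin, $d\psi$ is smooth near the cone and restricts to its volume form. Where $|\theta|<4/n$,
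\[
|d\psi|^2=\frac{f^2+n^{-2}f'^2}{J^2},\qquad J=\prod_{i=1}^{n-1}(\cos\theta-\kappa_i\sin\theta),
\]
where the $\kappa_i$ are the principal curvatures of $\Lambda$.

In this region $|\kappa_i\tan\theta|\le1/2$ and $\tan^2\theta\le1.01\,\theta^2$. Using $\sum\kappa_i=0$ and $\log(1-x)\ge-x-x^2$ for $|x|\le1/2$, we get $\log J\ge-(n+1.01|A_\Lambda|^2)\theta^2$. Therefore
\[
J^2\ge1-\frac3{64}n^2\theta^2=1-\frac{n^2\theta^2}{16}+\frac{n^2\theta^2}{64}\ge f^2+n^{-2}f'^2.
\]
So $|d\psi|\le1$ almost everywhere. Mollify $\psi$ and apply Stokes' theorem to a compact piece of the cone and to any current with the same boundary. In the limit, the mass of the piece is at most that of the competitor.
\end{proof}

We also use the following two results.

\smallskip
\noindent\emph{Hardt--Simon} \cite[Theorem 2.1]{HS}. Let $C\subset\R^{n+1}$ be an area-minimizing hypercone with an isolated singularity, and let $U$ be one of the two components of its complement. Then $U$ contains a smooth, properly embedded area-minimizing hypersurface which is asymptotic to $C$ at infinity and meets each ray of $U$ exactly once, transversally.

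\smallskip
\noindent\emph{Lyons--Sullivan} \cite[Theorem 3]{LS}. A regular Riemannian covering with nonamenable deck group carries a nonconstant bounded harmonic function.

\begin{proof}[Proof of Theorem \ref{main}]
Let $K$ be as in Example 3.1, and fix $g=2N-1$ with $N\ge N_0(K)$. For each large $m$, Theorem \ref{double} gives a minimal surface $S_m$ for the metric $dz^2+h_m^2g_{\Sp^2}$, bounding an open handlebody $\Omega_m$ of genus $g$. Its preimage $\Lambda_m\cong\Sigma_g\times\Sp^m$ is a closed embedded minimal hypersurface of $\Sp^n$, where $n=m+3$.

In this proof the constants may depend on $g$, but not on $m$. The surfaces $S_m$ lie in a compact set of embedded $C^2$ surfaces, and the metrics $m\bar g$ converge. So, with respect to $\bar g$, the principal curvatures of $S_m$ are at most $C\sqrt m$ in absolute value, and its normal injectivity radius is at least $c/\sqrt m$.

Two principal curvatures of $\Lambda_m$ are those of $S_m$. The other $m$ are equal, up to sign, to the normal derivative of $\log\cos\vartheta$, which is at most $\tan\vartheta\le C/\sqrt m$ in absolute value. Normal geodesics of $\Lambda_m$ are horizontal lifts of those of $S_m$. Consequently
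\[
|A_{\Lambda_m}|\le C\sqrt m,
\]
and $\Lambda_m$ has normal injectivity radius at least $c/\sqrt m$. For large $m$, Lemma \ref{lawlor} shows that the cone over $\Lambda_m$ is area-minimizing. This proves 1).

One component of $\Sp^n\setminus\Lambda_m$ is the preimage of $\Omega_m$, which is diffeomorphic to $H_g\times\Sp^m$. Apply the theorem of Hardt and Simon in the cone $U$ over this component. The resulting hypersurface $M$ is properly embedded, hence complete. Radial projection is a diffeomorphism from $M$ onto $U\cap\Sp^n$. This proves 2).
\end{proof}

\begin{proof}[Proof of Corollaries \ref{growth} and \ref{groups}]
Fix one admissible $g\ge3$, take $n\ge n_0(g)$, and let $M$ be the hypersurface just constructed. It has bounded $|A|$, since it is asymptotic to a cone with smooth link. It is transverse to the rays, so for a suitable unit normal $\nu$ the Jacobi field $\langle X,\nu\rangle$ is positive, where $X$ is the position vector. This function lifts to every covering space of $M$, and a positive Jacobi field implies stability \cite{FS}. Hence every covering space of $M$ is a complete stable minimal hypersurface immersed in $\R^{n+1}$.

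The free group $F_g$ acts freely, properly and isometrically on the universal cover $\widetilde M$. Fix $o\in\widetilde M$. Let $D$ be the largest distance by which a free generator moves $o$, and choose $\epsilon>0$ so that the translates of $B(o,\epsilon)$ are disjoint. The ball $B(o,kD+\epsilon)$ contains at least $(2g-1)^k$ of these translates, so the volume grows exponentially. Since $F_g$ is nonamenable, the theorem of Lyons and Sullivan gives a nonconstant bounded harmonic function on $\widetilde M$. This proves Corollary \ref{growth}.

Every countable free group is isomorphic to a subgroup of $F_g$, and so is the fundamental group of a covering space of $M$. Every countable group is isomorphic to $F/F'$ for a subgroup $F\subset F_g$ and a normal subgroup $F'$ of $F$. It is then the deck group of $\widetilde M/F'\to\widetilde M/F$. This proves Corollary \ref{groups}.
\end{proof}

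\noindent{\bf Remark 3.1.} The argument needs $n$ to be large and says nothing about the first nontrivial dimension $n=7$. The hypersurfaces in Theorem \ref{main} are embedded, but those in the corollaries are only immersed. We do not know whether every finitely presented group is the fundamental group of a complete area-minimizing hypersurface.

\end{document}
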